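\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lemma}{Lemma}[chapter]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Wb}{\overline W}
\newcommand{\qb}{\bar q}

\begin{document}

\title{Undecidability of the lifting problem\\ in non-abelian 2-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
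\maketitle

\chapter*{Introduction}

Let $1\to A\to B\to C\to 1$ be an exact sequence of sheaves of groups. Giraud \cite{Gi} attaches to a $C$-torsor $P$ the gerbe $\mathcal K(P)$ of its liftings to $B$. Debremaeker \cite{Deb} places the class $d(P)$ of this gerbe in a functorial set $H^2(A,\underline{\rm Int}(B))$, and $P$ lifts exactly when $d(P)$ is neutral. This leaves two questions, already for finite groups over a field.

\begin{enumerate}
\item[(1)] Given $P$, how does one recognize that $d(P)$ is neutral? This is the embedding problem of Galois theory.
\item[(2)] For which sequences is $d(P)$ neutral for every $P$ over every field? This asks for the lifting properties shared by all absolute Galois groups.
\end{enumerate}

Extending Serre's terminology, we call a surjection $B\to C$ as in (2) \emph{negligible}. We call it \emph{negligible over $k$} if the condition holds for all fields containing $k$.

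Several answers are known. For abelian $A$, Merkurjev and Scavia \cite{MS} describe the extensions negligible over $\mathbb C$ by a finite computation in group cohomology. Over a number field, question (1) is governed by the Brauer--Manin obstruction when $A$ is solvable, by work of Harpaz--Wittenberg \cite{HW} and Demeio \cite{Dem}. For connected bands over a number field, neutrality reduces to abelian cohomology and the real places \cite{Bo}. Over the function field of a complex curve every gerbe with linear algebraic band is neutral \cite{Spr}, and over that of a complex surface this remains true for semisimple bands \cite{CGP}.

We show that neither question has an effective answer in general. Let $D$ be the dihedral group of order $8$.

\begin{main}\label{A}
No algorithm decides whether a given surjection of finite $2$-groups $B\to D^3$ is negligible. If $k$ is algebraically closed of characteristic $0$, no algorithm decides whether a given surjection of finite $2$-groups $B\to D^2$ is negligible over $k$.
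\end{main}

In the next two statements, $K$ is any finitely generated extension of an algebraically closed field of characteristic $0$.

\begin{main}\label{B}
Let $K$ have transcendence degree at least $2$, for example $K=\mathbb C(x,y)$.
\begin{enumerate}
\item[\rm(i)] There is a $D^2$-torsor $P$ over $K$ such that no algorithm decides, given a surjection of finite $2$-groups $B\to D^2$, whether $P$ lifts to $B$.
\item[\rm(ii)] There are a single surjection of finite $2$-groups $B\to C$ and a computable sequence of $C$-torsors $P_n$ over $K$ such that no algorithm decides whether $P_n$ lifts to $B$.
\end{enumerate}
\end{main}

\begin{main}\label{C}
Let $K$ have transcendence degree at least $3$. No algorithm decides, given a split semisimple group $H$ and a class in $H^2(K,{\rm lien}(H))$, whether the class is neutral.
\end{main}

All our groups $B$ have nilpotency class $2$ and exponent $4$. So undecidability begins at the first step beyond abelian kernels. By the results just recalled, the bounds $2$ and $3$ on the transcendence degree are optimal. It also follows that the existence of a $K$-point is undecidable for homogeneous spaces of ${\rm SL}_N$ and for smooth projective geometrically unirational varieties (Corollary \ref{hom}). For arbitrary varieties this was proved by Kim--Roush \cite{KR} and Eisentr\"ager \cite{Ei}, using varieties built from elliptic curves.

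Chapter \ref{c1} turns equations between quaternion algebras into lifting problems. Chapter \ref{c2} turns Diophantine equations into plane configurations, in characteristics $0$ and $2$ at once. It adapts the constructions of von Staudt, as used by Mn\"ev \cite{Mn}, and the method of Kim and Roush. Chapter \ref{c3} joins the two. Its main observation is that, after reduction along a dyadic valuation, a product of three slots of a quaternion algebra is again a slot exactly when three points are collinear. The idea of studying slots over $\mathbb C(x,y)$ by dyadic reduction is due to Chapman and Tignol \cite{CT}. This gives Theorem \ref{B} and the second half of Theorem \ref{A}. Chapter \ref{c4} proves the first half by a different method, which uses orderings to encode a problem of homotopy theory. Global obstructions to systems of sign conditions appear earlier in the work of G{\l}adki and Marshall \cite{GM}. Chapter \ref{c5} proves Theorem \ref{C}.

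We write $\Gamma_F$ for the absolute Galois group of a field $F$. Torsors and gerbes are taken on the \'etale site of $F$.

\tableofcontents

\chapter{Gerbes of liftings over a field}\label{c1}

Let $B\to C$ be a surjection of finite groups. A $C$-torsor $P$ over $F$ is given by a continuous homomorphism $\rho\colon\Gamma_F\to C$, up to conjugacy. The gerbe $\mathcal K(P)$ has a section if and only if $\rho$ lifts to a continuous homomorphism $\Gamma_F\to B$. The lifting is not required to be surjective.

\section{Quaternion classes}

Let $F$ have characteristic different from $2$. We identify $H^1(F,\F_2)$ with $F^\times/F^{\times2}$ and $H^2(F,\F_2)$ with $\Br(F)[2]$. The cup product of $a$ and $b$ is then the class $(a,b)$ of a quaternion algebra. We use three standard facts; see \cite[Ch.~III]{Lam} for the first two and \cite[\S5]{JW} for the third, which is due to Witt.

\begin{enumerate}
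\item[(Q1)] The form $\langle a,b\rangle$ represents $c\in F^\times$ if and only if $(ac,bc)=0$. In particular $(a,1-a)=0$.
\item[(Q2)] The form $\langle x,y,-xy\rangle$ represents $a\in F^\times$ if and only if $(a,b)=(x,y)$ for some $b$. One then calls $a$ a \emph{slot} of $(x,y)$. If $a$ is not a square, this holds if and only if $F(\sqrt a)$ splits $(x,y)$.
\item[(Q3)] Let $F'$ be complete for a discrete valuation with uniformizer $z$ and residue field $F$. Every class in $\Br(F')[2]$ is uniquely of the form $\gamma+(z,a)$ with $\gamma\in\Br(F)[2]$ and $a\in F^\times/F^{\times2}$. If $a$ is not a square, its index is twice the index of $\gamma$ over $F(\sqrt a)$.
\end{enumerate}

\begin{lemma}\label{spec}
Let $F'$ carry a discrete valuation with uniformizer $z$ and residue field $F$. Put $s(z^nu)=\bar u$ for every unit $u$. If $\sum(a_i,b_i)=0$ over $F'$, then $\sum(s(a_i),s(b_i))=0$ over $F$.
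\end{lemma}

\begin{proof}
We have $(z^nu,z^mv)=(u,v)+(z,(-1)^{nm}u^mv^n)$. Pass to the completion and take the first component in (Q3).
\end{proof}

\section{Symbol systems}

\begin{definition}
A \emph{symbol system} $S$ of rank $r$ has parameters $a_1,b_1,\dots,a_r,b_r$ and unknowns $f_1,\dots,f_n$, together called its \emph{letters}. It consists of finitely many equations $\sum_j(m_j,m_j')=0$, where the $m_j$ and $m'_j$ are products of letters. Letters take their values in $F^\times/F^{\times2}$.
\end{definition}

Suppose that $S$ has $e$ equations. Put the $r$ equations $(a_i,b_i)=0$ in front of them and expand all of them bilinearly. The coefficients define a bilinear map
\[
\beta\colon U\times U\to Z,\qquad U=\F_2^{2r+n},\quad Z=\F_2^{r+e}.
\]
Let $B_S$ be the set $U\times Z$ with the group law
\[
(u,z)(u',z')=(u+u',\,z+z'+\beta(u,u')).
\]
Its squares and commutators lie in the central subgroup $Z$. The single equation $(a,b)=0$ gives in this way the group $D$. So the projection to the first $2r$ coordinates of $U$ and the first $r$ coordinates of $Z$ is a surjection
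\[
B_S\to D^r .
\]

A $D^r$-torsor $P$ determines square classes $a_1,b_1,\dots,a_r,b_r$ through the map $D^r\to\F_2^{2r}$. We call them the \emph{invariants} of $P$. They satisfy $(a_i,b_i)=0$, and all classes with this property occur. We say that $P$ has \emph{type} $(x_1,\dots,x_r)$ if its invariants are $x_1,1-x_1,\dots,x_r,1-x_r$.

\begin{proposition}\label{lift}
A $D^r$-torsor over $F$ lifts to $B_S$ if and only if $S$ has a solution in $F$ when the parameters are set equal to its invariants.
\end{proposition}

\begin{proof}
A continuous map $(u,z)\colon\Gamma_F\to B_S$ is a homomorphism if and only if $u$ is a homomorphism and the coboundary of the cochain $z$ is $(\sigma,\tau)\mapsto\beta(u(\sigma),u(\tau))$. The torsor prescribes the first $2r$ components of $u$ and the first $r$ components of $z$. The other components of $u$ are square classes $f_1,\dots,f_n$. The other components of $z$ exist exactly when the $e$ sums of cup products in $S$ vanish.
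\end{proof}

\begin{remark}\label{extra}
We may regard $s$ of the unknowns as further parameters. The same proof then applies to the surjection $B_S\to D^r\times\F_2^s$.
\end{remark}

\begin{proposition}\label{versal}
Let $k$ have characteristic $0$. Suppose that $S$ has a solution in the rational function field $k(x_1,\dots,x_r)$ for the parameters $x_i,1-x_i$. Then $B_S\to D^r$ is negligible over $k$. If $k=\Q$, it is negligible.
\end{proposition}

\begin{proof}
Let $P$ be a $D^r$-torsor over a field $F$.
\begin{itemize}
\item Suppose $F\supset k$, and let $a_i,b_i$ represent the invariants of $P$. The conics $a_iu_i^2+b_iv_i^2=1$ are rational, so the function field $F'$ of their product is purely transcendental over $F$. The elements $x_i=a_iu_i^2$ are algebraically independent, and $P$ has type $(x_1,\dots,x_r)$ over $F'$. Thus $S$ has a solution in $F'$ for the parameters $a_i,b_i$. Applying Lemma \ref{spec} $r$ times gives a solution in $F$.
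\item Suppose that $k=\Q$ and that $F$ has odd characteristic. Choose a complete discrete valuation ring of characteristic $0$ with residue field $F$, and lift $a_i,b_i$ to units. By Hensel's lemma the lifts still satisfy $(a_i,b_i)=0$. The first case gives a solution in the fraction field, and Lemma \ref{spec} gives one in $F$.
\item If $F$ has characteristic $2$, then ${\rm cd}_2(\Gamma_F)\le1$. So homomorphisms from $\Gamma_F$ lift along every surjection of finite groups whose kernel is a $2$-group \cite[I.3.4, II.2.2]{Se}.\qedhere
\end{itemize}
\end{proof}

\chapter{Configurations and Diophantine equations}\label{c2}

The constructions of this chapter will later be reduced along a valuation of residue characteristic $2$. For this reason they must use only closed conditions, and they must work in characteristics $0$ and $2$ alike.

\section{Configurations}

Let $F$ be any field and let $x,y\in F$. The \emph{base points} of $\PP^2(F)$ are
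\begin{gather*}
e_1=(1:0:0),\quad e_2=(0:1:0),\quad e_3=(0:0:1),\\
p_1=(0:1:1),\quad p_2=(1:0:1),\quad p_3=(0:x:1),\quad p_4=(y:0:1).
\end{gather*}

\begin{definition}
A \emph{configuration} consists of finitely many unknown points and finitely many triples, whose entries are unknown points or base points. A \emph{realization} over $F$ assigns to the unknown points elements of $\PP^2(F)$ so that every triple lies on a line. Points are allowed to coincide.
\end{definition}

\begin{theorem}\label{staudt}
Let $V\subset\PP^N$ be given by homogeneous polynomials with coefficients in $\Z[x,y]$. One can compute a configuration which, for every field $F$ and all $x,y\in F$, has a realization over $F$ if and only if $V(F)\ne\emptyset$.
\end{theorem}

\begin{proof}
Write $uv$ for the line through two distinct points. The intersection of two distinct lines $uv$ and $u'v'$ is determined by two triples. For $a\in F$ put $[a]=(a:0:1)$ and $[a]'=(0:a:1)$, and put $[\infty]=e_1$, $[\infty]'=e_2$. An unknown point on the line $e_1e_3$ is thus a variable with values in $F\cup\{\infty\}$.

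\begin{enumerate}
\item \emph{Constants.} Let $d=p_1p_2\cap e_1e_2=(1:-1:0)$. Projection from $d$ exchanges $[a]$ and $[a]'$ for all $a$. So we have $[0]$, $[1]$, $[x]$ and $[y]$. We also have $(1:1:1)=p_2e_2\cap p_1e_1$. Projecting this point from $e_3$ to $e_1e_2$, and then from $p_1$ to $e_1e_3$, gives $[-1]$.

\item \emph{Inverse.} Projecting $[a]$ from $p_1$ to $e_1e_2$ gives $(a:-1:0)$. Projecting this from $p_2$ to $e_2e_3$ gives $[1/a]'$. Both projections are bijections between lines, so this is valid for $a=0$ and $a=\infty$ too.

\item \emph{Sum and product.} Let $a,b\in F$. Projecting $[a]e_2\cap[b]'e_1=(a:b:1)$ from $d$ to $e_1e_3$ gives $[a+b]$. The line through $(a:-1:0)$ and $[b]'$ meets $e_1e_3$ in $[ab]$. Every point in these constructions is uniquely determined. Hence finite inputs force the correct output.

If an input is $\infty$, the same triples admit a realization with output $\infty$. To see this, work over $F(t)$. Replace that input by $t^{-2}$, and replace the other input $c$ by $c+t$ if it is finite and by $t^{-1}$ if it is not. The sum and the product have a pole at $t=0$. Now specialize all points at $t=0$, which preserves collinearity.

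\item \emph{Equations.} Let $h\in\Z[x,y][z_1,\dots,z_m]$. Compute $h$ by sums and products, using an expression in which every $z_i$ occurs, and call the output $c$. Require moreover that $c$ be an output of the product construction with inputs $0$ and $c$. By step 3, this can be realized exactly when the following condition holds:
\[
\langle h\rangle:\qquad\text{some $z_i$ equals $\infty$, or }\ h(z_1,\dots,z_m)=0.
\]

\item \emph{The scheme $V$.} Take variables $z_{ij}$ for $0\le i,j\le N$, with $z_{ii}=1$ and $z_{ji}=1/z_{ij}$. Impose $\langle z_{ij}z_{jl}z_{li}-1\rangle$ for all $i,j,l$. Impose $\langle h(z_{0j},\dots,z_{Nj})\rangle$ for all $j$ and all given equations $h$ of $V$.

Consider a realization. If $z_{ij}=z_{jl}=\infty$, then $z_{lj}=z_{ji}=0$, and $\langle z_{lj}z_{ji}z_{il}-1\rangle$ forces $z_{il}=\infty$. So the relation $z_{ij}=\infty$ is transitive and irreflexive. Hence there is a $j$ for which all $z_{ij}$ are finite, and $(z_{0j}:\dots:z_{Nj})\in V(F)$.

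Conversely, let $(T_0:\dots:T_N)\in V(F)$. Replace the zero coordinates by $t$, form the ratios $z_{ij}=T_i/T_j$, and specialize at $t=0$. If $T_j=0$, then some $z_{ij}$ is $\infty$. If $T_j\neq0$, then $(z_{ij})_i$ represents the given point. So all conditions hold.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}\label{extra2}
The same proof allows coefficients in $\Z[x,y,t_0,\dots,t_s]$, if the points $[t_i]$ are added to the base points.
\end{remark}

\section{Diophantine equations in two characteristics}

Let $\OO=\Z[\frac{1+\sqrt{-7}}2]$. A \emph{Diophantine system} $\Sigma$ is a finite set of equations of the forms
\[
c_i=1,\qquad c_i+c_j=c_l,\qquad c_ic_j=c_l .
\]
Every system of polynomial equations over $\Z$ can be rewritten in this way. Denef \cite{Den} proved that $\Z$ is a Diophantine subset of $\OO$. The definition can be taken with coefficients in $\Z$: replace the generator of $\OO$ by an unknown root of $T^2-T+2$, and note that conjugation is an automorphism. By the theorem of Davis, Putnam, Robinson and Matiyasevich, every computably enumerable set of integers is therefore defined over $\OO$ by a Diophantine system. In particular, \emph{no algorithm decides whether $\Sigma$ has a solution in $\OO$.}

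Consider the elliptic curve
\[
E\colon\ Y^2+XY=X^3-X^2-2X-1
\]
over $\Z[1/7]$. It has discriminant $-7^3$ and $j$-invariant $-3375$. Let $k$ be algebraically closed of characteristic $0$ or $2$. Then ${\rm End}(E_k)=\OO$. In characteristic $0$ this is classical. Over $\F_2$ the curve has two points, so it is ordinary and its Frobenius is a root of $T^2-T+2$, which generates the maximal order $\OO$.

Let $L=k(E\times E)$ and let $\pi_1,\pi_2\in E(L)$ be the two projections. Then
\[
E(L)=E(k)\oplus\OO\pi_1\oplus\OO\pi_2 .
\]
Let $M,N\in E(L)$ have $X$-coordinates $(\mu_0:\mu_1)$ and $(\nu_0:\nu_1)$ in $\PP^1(L)$. We write $M\sim N$ if the cubic form
\begin{equation}\label{cubic}
\sum_{i,j\in\{0,1\}}\mu_i\nu_j\,T_{ij}^3
\end{equation}
has a nontrivial zero in $L$.

\begin{lemma}\label{dep}\mbox{}
\begin{enumerate}
\item[\rm(i)] If $M$ and $N$ are $\OO$-multiples of one point of $E(L)$, then $M\sim N$.
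\item[\rm(ii)] Let $M\equiv a\pi_1+b\pi_2$ and $N\equiv c\pi_1+d\pi_2$ modulo $E(k)$. If $M\sim N$, then $ad=bc$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The form \eqref{cubic} is defined over a subfield of transcendence degree at most $1$ over $k$. It has degree $3$ in $4$ variables, so Tsen's theorem applies.

(ii) Suppose $ad\ne bc$. Then $(M,N)\colon E^2\to E^2$ is a translate of an isogeny. So it is a purely inseparable morphism followed by a finite \'etale one. The flag $(0,0)\in\{0\}\times E$ defines a valuation on the function field of the target, with value group $\Z^2$. The two $X$-coordinates have values $(-2,0)$ and $(0,-2)$. Extend this valuation to $L$ along $(M,N)$. The ramification index is a power of $2$, so the values of $X(M)$ and $X(N)$ remain independent modulo $3$. The nonzero terms of \eqref{cubic} therefore have distinct values, and there is no nontrivial zero.
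\end{proof}

\begin{theorem}\label{KR}
From $\Sigma$ one can compute a closed subscheme $V_\Sigma$ of a projective space over $\Z[x,y]$ with the following property. For every algebraically closed field $k$ of characteristic $0$ or $2$,
\[
V_\Sigma(k(x,y))\ne\emptyset\iff\Sigma\text{ has a solution in }\OO .
\]
\end{theorem}

\begin{proof}
For each unknown $c_i$ take points $M_i,N_i\in E(L)$ subject to
\begin{equation}\label{vars}
M_i\sim\pi_1,\qquad N_i\sim\pi_2,\qquad M_i+N_i\sim\pi_1+\pi_2 .
\end{equation}
For the three kinds of equations in $\Sigma$ impose, respectively,
\begin{equation}\label{eqs}
M_i=\pi_1,\qquad M_i+M_j=M_l,\qquad M_i+\pi_2\sim M_l+N_j .
\end{equation}
If $(c_i)$ solves $\Sigma$, then $M_i=c_i\pi_1$ and $N_i=c_i\pi_2$ satisfy these conditions by Lemma \ref{dep}(i). For the last one, note that $c_ic_j\pi_1+c_j\pi_2=c_j(c_i\pi_1+\pi_2)$. Conversely, by Lemma \ref{dep}(ii), conditions \eqref{vars} give $M_i\equiv c_i\pi_1$ and $N_i\equiv c_i\pi_2$ for some $c_i\in\OO$. Conditions \eqref{eqs} then show that $(c_i)$ solves $\Sigma$.

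It remains to write these conditions over $k(x,y)$, where $x=X(\pi_1)$ and $y=X(\pi_2)$. The equation of $E$ is quadratic in $Y$, with discriminant $\delta(X)=4X^3-3X^2-8X-4$. This is nonzero modulo $2$. Put
\[
R=\Z[x,y][1/(7\delta(x)\delta(y))].
\]
Adjoining the $Y$-coordinates of $\pi_1$ and $\pi_2$ gives a finite \'etale $R$-algebra $R'$ with $R'\otimes_Rk(x,y)=L$.

Over $R'$ consider the curve $E$ and the closed subscheme of $E\times E\times\PP^3$ defined by \eqref{cubic}. Their Weil restrictions to $R$ are projective. Fix, once and for all, projective embeddings and equations for these two restrictions, for the points $\pi_1,\pi_2$, and for the graphs of the addition and of the projections to $E$. Conditions \eqref{vars} and \eqref{eqs} then define, by copies of these equations, a closed subscheme of a product of projective spaces over $R$. Apply the Segre embedding and clear denominators to obtain $V_\Sigma$.
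\end{proof}

\chapter{Liftings over function fields}\label{c3}

\section{Dyadic pairs}

\begin{definition}
Let $K$ be a field containing $\Qb$. A pair $x,y\in K$ is \emph{dyadic} if $K$ has a valuation with divisible value group for which $x,y$ are units, and whose residue field is a rational function field
\[
\kappa=k_0(\bar x,\bar y,u_3,\dots,u_n)
\]
in the indicated variables over an algebraically closed field $k_0$ of characteristic $2$.
\end{definition}

The elements of a dyadic pair are algebraically independent over $\Qb$, since their residues are algebraically independent over $k_0$.

\begin{lemma}\label{pair}
Let $K$ be finitely generated of transcendence degree $n\ge2$ over an algebraically closed field $k$ of characteristic $0$. Then $K$ contains a dyadic pair.
\end{lemma}

\begin{proof}
Extend the $2$-adic valuation of $\Q$ to $k$. The value group is divisible and the residue field $k_0$ is algebraically closed. Write $K$ as the function field of an irreducible hypersurface $h(u_1,\dots,u_n,\theta)=0$. After an affine change of coordinates, the origin is a smooth point and $h=\theta+(\text{terms of degree}\ge2)$. Replace $h$ by $c^{-1}h(cu,c\theta)$, where $c\in k^\times$ has large value. Then $h$ has integral coefficients and reduces to $\theta$.

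By Hensel's lemma, $h$ has a root $\theta$ in the henselization of $k(u_1,\dots,u_n)$ at the Gauss valuation. So $K$ embeds in this henselization over $k(u_1,\dots,u_n)$. The induced valuation on $K$ has the value group of $k$ and the residue field $k_0(\bar u_1,\dots,\bar u_n)$. Take $x=u_1$ and $y=u_2$.
\end{proof}

\section{The plane of slots}

Fix a dyadic pair $x,y$ in $K$. We denote its residues again by $x,y$. Every $a\in K^\times$ is a square times a unit $u$. Sending $a$ to $\bar u$ defines a homomorphism
\[
\lambda\colon K^\times/K^{\times2}\to\kappa^\times/\kappa^{\times2}.
\]
Consider the quadratic form
\[
q(v)=xv_1^2+yv_2^2-xyv_3^2 .
\]
Let $W\subset K^\times/K^{\times2}$ be the set of classes of its nonzero values. By (Q2) these are the slots of $(x,y)$. Let $\qb$ be the reduction of $q$, and define $\Wb\subset\kappa^\times/\kappa^{\times2}$ in the same way. For $u,v\in\kappa^3$ put
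\[
b(u,v)=xu_1v_1+yu_2v_2+xyu_3v_3 .
\]

\begin{lemma}\label{key}\mbox{}
\begin{enumerate}
\item[\rm(i)] The form $\qb$ induces a bijection $\PP^2(\kappa)\to\Wb$, and $1\notin\Wb$.
\item[\rm(ii)] The form $q$ is anisotropic. If $v\in\PP^2(K)$ has reduction $\bar v$, then $\lambda(q(v))=\qb(\bar v)$. In particular $\lambda(W)\subset\Wb$.
\item[\rm(iii)] If $u,v,w\in\PP^2(K)$ are collinear, then $q(u)q(v)q(w)\in W$.
\item[\rm(iv)] For $u,v,w\in\PP^2(\kappa)$, we have $\qb(u)\qb(v)\qb(w)\in\Wb$ if and only if $u,v,w$ are collinear.
\item[\rm(v)] For $u,v\in\PP^2(\kappa)$, we have $\qb(u)\qb(v)\in\Wb$ if and only if $b(u,v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa^{(2)}$ be the subfield of squares of $\kappa$. The elements $1,x,y,xy$ form a basis of the field $\kappa^{(2)}(x,y)$ over $\kappa^{(2)}$. The map $\qb$ is an additive bijection from $\kappa^3$ onto the span of $x,y,xy$, and $\qb(cv)=c^2\qb(v)$. This gives (i). Scaling a nonzero vector of $K^3$ so that it is integral with nonzero reduction gives (ii).

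On a two-dimensional subspace of $K^3$, the form $q$ is isometric to some $c\langle1,d\rangle$. The nonzero values of $\langle1,d\rangle$ form a group containing the squares. So a product of three nonzero values of $c\langle1,d\rangle$ is again a value, which gives (iii).

A nonzero element of $\kappa^{(2)}(x,y)$ has its class in $\Wb$ exactly when its coefficient of $1$ vanishes. A product of three elements of $\{x,y,xy\}$ is a square only when the three are distinct. As signs play no role in characteristic $2$, the coefficient of $1$ in $\qb(u)\qb(v)\qb(w)$ is
\[
x^2y^2\sum_{\sigma\in \mathfrak S_3}u_{\sigma(1)}^2v_{\sigma(2)}^2w_{\sigma(3)}^2=\bigl(xy\det(u,v,w)\bigr)^2 .
\]
In the same way, the coefficient of $1$ in $\qb(u)\qb(v)$ is $b(u,v)^2$. This gives (iv) and (v).
\end{proof}

Let $\Sigma$ be a Diophantine system, and take the configuration attached to $V_\Sigma$ by Theorem \ref{staudt}. For each unknown point $u$ introduce an unknown $f_u$. For the base points put
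\begin{gather*}
f_{e_1}=x,\qquad f_{e_2}=y,\qquad f_{e_3}=xy,\\
f_{p_1}=y(1-x),\quad f_{p_2}=x(1-y),\quad f_{p_3}=xy(1-x),\quad f_{p_4}=xy(1-y).
\end{gather*}
Up to sign these are the values of $q$ at the base points, and $-1$ is a square in $K$. Let $\mathcal M_\Sigma$ be the list consisting of the unknowns $f_u$ and of the products $f_uf_vf_w$ for all triples $(u,v,w)$ of the configuration. Its members are monomials in $x,1-x,y,1-y$ and the unknowns.

\begin{proposition}\label{mono}\mbox{}
\begin{enumerate}
\item[\rm(i)] If $\Sigma$ has a solution in $\OO$, the unknowns can be chosen in $\Qb(x,y)^\times$ so that every $m\in\mathcal M_\Sigma$ is a value of $q$ over $\Qb(x,y)$.
\item[\rm(ii)] If the unknowns can be chosen in $K^\times$ so that $\lambda(m)\in\Wb$ for every $m\in\mathcal M_\Sigma$, then $\Sigma$ has a solution in $\OO$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By Theorems \ref{KR} and \ref{staudt}, the configuration has a realization over $\Qb(x,y)$. Put $f_u=q(u)$ and apply Lemma \ref{key}(iii) to this field.

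(ii) By Lemma \ref{key}(i), each $\lambda(f_u)$ corresponds to a unique point of $\PP^2(\kappa)$. By (ii) of that lemma, the $f_u$ of a base point corresponds to the same base point over $\kappa$. By (iv), these points form a realization over $\kappa$. Hence $V_\Sigma(\kappa)\neq\emptyset$. Since $V_\Sigma$ is projective, we can specialize $u_3,\dots,u_n$ one at a time and obtain a point over $k_0(x,y)$. Now apply Theorem \ref{KR} in characteristic $2$.
\end{proof}

\section{The undecidability theorem}

Let $S_\Sigma$ be the symbol system of rank $2$ with parameters $x,1-x,y,1-y$ and equations
\[
(m,g_m)+(x,y)=0\qquad(m\in\mathcal M_\Sigma),
\]
where the $g_m$ are new unknowns. Write $B_\Sigma$ for $B_{S_\Sigma}$. The surjection $B_\Sigma\to D^2$ is computable from $\Sigma$ and does not depend on $K$.

\begin{theorem}\label{geom}
Let $x,y$ be a dyadic pair in $K$, and let $P$ be a $D^2$-torsor over $K$ of type $(x,y)$. The following are equivalent.
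\begin{enumerate}
\item[\rm(i)] $\Sigma$ has a solution in $\OO$.
\item[\rm(ii)] $B_\Sigma\to D^2$ is negligible over $\Qb$.
\item[\rm(iii)] $P$ lifts to $B_\Sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (i). By Proposition \ref{mono}(i) and (Q2), $S_\Sigma$ has a solution in $\Qb(x,y)$. Proposition \ref{versal} gives (ii). Clearly (ii) implies (iii). Assume (iii). By Proposition \ref{lift}, $S_\Sigma$ has a solution in $K$. By (Q2) every $m\in\mathcal M_\Sigma$ then lies in $W$, so $\lambda(m)\in\Wb$. Proposition \ref{mono}(ii) gives (i).
\end{proof}

Together with Lemma \ref{pair}, this proves Theorem \ref{B}(i). Now let $k$ be algebraically closed of characteristic $0$ and take $K=k(x,y)$. Negligibility over $k$ follows from (ii) and implies (iii). This proves the second assertion of Theorem \ref{A}.

\begin{proof}[Proof of Theorem \ref{B}{\rm(ii)}]
Fix $\Sigma$ such that the set $\mathcal N$ of integers $n$ for which $\Sigma$ has a solution in $\OO$ with $c_1=n$ is not computable. In the proof of Theorem \ref{KR}, the Weil restriction of $E$ is embedded in some $\PP^s_R$. Add the equations expressing that $M_1=(t_0:\dots:t_s)$, with the $t_i$ as parameters. By Remark \ref{extra2} we get one configuration with additional base points $[t_i]$. Treat the classes $f_{[t_i]}=q([t_i])=x(t_i^2-y)$ as additional parameters. By Remark \ref{extra} we get one surjection $B\to C=D^2\times\F_2^{s+1}$.

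Given $n$, compute coprime coordinates $t_i\in\Z[x,y]$ for the $R$-point $n\pi_1$. Since $R$ is a localization of $\Z[x,y]$ and has trivial Picard group, they generate the unit ideal of $R$. So they represent $n\pi_1$ in both characteristics. Let $P_n$ be the product of $P$ and the Kummer torsors of the elements $x(t_i^2-y)$. The proofs of Theorem \ref{KR} and Proposition \ref{mono} now show that $P_n$ lifts to $B$ if and only if $n\in\mathcal N$.
\end{proof}

\begin{corollary}\label{hom}
Let $K$ be as in Lemma \ref{pair}, with dyadic pair $x,y$. For varieties defined over $\Qb(x,y)$, the existence of a $K$-point is undecidable in each of the following classes:
\begin{enumerate}
\item[\rm(i)] homogeneous spaces of special linear groups whose geometric stabilizers are finite $2$-groups;
\item[\rm(ii)] smooth projective geometrically unirational varieties.
\end{enumerate}
\end{corollary}

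\begin{proof}
Take $P$ defined over $\Qb(x,y)$. Embed $B_\Sigma$ in ${\rm SL}_N$, let $A$ be the kernel of $B_\Sigma\to D^2$, and let $X$ be the twist of ${\rm SL}_N/A$ by $P$. The quotient stack of $X$ by ${\rm SL}_N$ is $\mathcal K(P)$. Since ${\rm SL}_N$-torsors over fields are trivial, $X$ has a point over a field exactly when $P$ lifts over that field. This proves (i).

Compute a smooth projective compactification $X^c$ by resolution of singularities. If $X^c(K)\ne\emptyset$, then $X(K((t)))\ne\emptyset$ by the implicit function theorem. So $S_\Sigma$ has a solution in $K((t))$, and hence in $K$ by Lemma \ref{spec}. Thus $X^c(K)\neq\emptyset$ if and only if $X(K)\neq\emptyset$, which proves (ii).
\end{proof}

\chapter{Liftings over all fields}\label{c4}

The use of Tsen's theorem restricts Theorem \ref{geom} to fields containing $\Qb$. To treat all fields we work over $K=\Q(x_1,x_2,x_3)$ and use its orderings in place of the dyadic valuation.

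\section{Sign conditions}

\begin{lemma}\label{signs}
Consider the letters $x_i,1-x_i$ $(i=1,2,3)$ and $f_1,\dots,f_n$. Let $\mathcal T\subset\{+,-\}^{6+n}$ contain $(+,\dots,+)$. One can compute a symbol system of rank $3$, with additional unknowns, which has the following property. Elements $f_1,\dots,f_n\in K^\times$ extend to a solution in $K$ if and only if the sign vector of the letters lies in $\mathcal T$ for every ordering of $K$.
\end{lemma}

\begin{proof}
It suffices to exclude one vector $\sigma\ne(+,\dots,+)$. Choose a letter $b$ that is negative in $\sigma$. Let $c_1,\dots,c_{5+n}$ be the other letters, each multiplied by $b$ if it is negative in $\sigma$. An ordering has sign vector $\sigma$ exactly when all $c_j$ are positive and $b$ is negative.

By Artin--Schreier theory, no such ordering exists if and only if $b=\sum_Is_I\prod_{j\in I}c_j$, where the $s_I$ are sums of squares. Every sum of squares in $K$ is a sum of $16$ squares \cite[Cor.~0.3]{Ja}. So the condition says that $b$ is represented by the form $\langle m_1,\dots,m_l\rangle$ in which each product $\prod_{j\in I}c_j$ is listed $16$ times.

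This holds if and only if there are $d_1,\dots,d_l\in K^\times$, with $d_1=m_1$ and $d_l=b$, such that $\langle d_{j-1},m_j\rangle$ represents $d_j$ for $j\ge2$. Indeed, for $1<j<l$ one can take for $d_j$ the $j$-th partial sum of a representation of $b$, or $m_j$ if that sum is zero; the converse follows by induction. By (Q1) these conditions are the equations $(d_{j-1}d_j,m_jd_j)=0$.
\end{proof}

\section{Octant diagrams}

Let $\Sp$ be the unit sphere of $\R^3$. For $\tau\in\{+,-\}^3$ let $\Sp_\tau$ be its intersection with the closed octant of signs $\tau$.

\begin{definition}
An \emph{octant diagram} is a finite simplicial complex $\Delta$ with eight subcomplexes $\Delta_\tau$. It is \emph{solvable} if there is a continuous map $g\colon\Sp\to|\Delta|$ with $g(\Sp_\tau)\subset|\Delta_\tau|$ for all $\tau$.
\end{definition}

\begin{lemma}\label{word}
No algorithm decides whether an octant diagram is solvable.
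\end{lemma}

\begin{proof}
By the Novikov--Boone theorem \cite[Ch.~12]{Ro}, there is a finite complex $Y$ in which one cannot decide whether an edge loop is null-homotopic. Given a loop, subdivide the four quarters of the equator of $\Sp$ so that the loop becomes a simplicial map from the equator to $Y$. Let $M$ be its simplicial mapping cylinder. Triangulate the lower hemisphere as the cone over the equator, and glue it to $M$ to obtain $\Delta$. Put $\Delta_\tau=\Sp_\tau$ for the four lower octants and $\Delta_\tau=M$ for the four upper ones.

A solution $g$ maps each quarter of the equator into itself. So on the equator it is homotopic to the identity. It also maps the upper hemisphere into $M$. Hence the equator is null-homotopic in $M$, that is, the loop is null-homotopic in $Y$. Conversely, a null-homotopy in $M$ and the identity of the lower hemisphere together form a solution.
\end{proof}

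\section{The lifting problem of a diagram}

Given an octant diagram, take an unknown $\varepsilon$, and unknowns $f_{v,i}$ for all vertices $v$ and all $i\in\{1,2,3\}$. Impose the following conditions at every ordering.

\begin{enumerate}
\item[(S1)] If $x_i<0$, then $\varepsilon<0$ and $f_{v,i}>0$ for all $v$.
\item[(S2)] Suppose $x_1,x_2,x_3>0$ and $\varepsilon<0$, and let $\tau$ be the sign vector of $(1-x_1,1-x_2,1-x_3)$. Then $\{v: f_{v,i}<0\text{ for some }i\}$ is a simplex of $\Delta_\tau$. It contains a vertex $v$ with $f_{v,i}<0$ for all $i$.
\end{enumerate}

The vector $(+,\dots,+)$ satisfies both conditions. Let $S_\Delta$ be the symbol system given by Lemma \ref{signs}, and write $B_\Delta$ for $B_{S_\Delta}$.

\begin{theorem}\label{real}
Let $P$ be a $D^3$-torsor over $K$ of type $(x_1,x_2,x_3)$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] The diagram is solvable.
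\item[\rm(ii)] $B_\Delta\to D^3$ is negligible.
\item[\rm(iii)] $P$ lifts to $B_\Delta$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Propositions \ref{lift} and \ref{versal} and Lemma \ref{signs}, each of (ii) and (iii) is equivalent to the existence of $\varepsilon,f_{v,i}\in K^\times$ satisfying (S1) and (S2). We show that (i) is equivalent to this too.

\medskip
\noindent\emph{From functions to a map.}
Write $\varepsilon$ and the $f_{v,i}$ as quotients of polynomials. Cut $\R^3$ by the coordinate planes and by the planes $\langle\omega,m-m'\rangle=0$, where $m\ne m'$ run through the exponent vectors occurring in these polynomials. We call the resulting closed three-dimensional cones \emph{chambers}. For $\omega\in\R^3$ let ${\rm val}_\omega$ be the monomial valuation with ${\rm val}_\omega(x_i)=\omega_i$. On a chamber $c$, each of our functions $h$ has a leading term $\alpha x^m$ with $\alpha\in\Q^\times$, and ${\rm val}_\omega(h)=\langle\omega,m\rangle$ for all $\omega\in c$.

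Choose $\omega$ in the interior of $c$ with $\Q$-linearly independent coordinates. For each $\eta\in\{\pm1\}^3$ there is an ordering of $K$ in which a function with $\omega$-leading term $\alpha x^m$ has the sign of $\alpha\eta^m$. Put $\eta_0=(1,1,1)$. We apply (S1) to these eight orderings.
\begin{itemize}
\item The function $\varepsilon$ is negative at the seven points $\eta\ne\eta_0$. A nontrivial character of $\{\pm1\}^3$ takes each value four times, so $\varepsilon$ is negative at $\eta_0$ as well.
\item The function $f_{v,i}$ is positive whenever $\eta_i=-1$. So its leading exponent $m$ has $m_j$ even for $j\ne i$, and $f_{v,i}$ is negative at $\eta_0$ exactly when $m_i$ is odd. In that case we call the pair $(v,i)$ \emph{odd on $c$}.
\end{itemize}
At $\eta_0$, the element $1-x_i$ has the sign of $\omega_i$. Let $\tau$ be the octant containing $c$. By (S2), the set
\[
\sigma(c)=\{v:(v,i)\text{ is odd on $c$ for some }i\}
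\]
is a simplex of $\Delta_\tau$. It contains a vertex $v(c)$ for which all three pairs $(v(c),i)$ are odd on $c$.

Suppose that two chambers $c,c'$ have a nonzero common point. Their intersection is a rational cone, so it contains a primitive vector $\rho\in\Z^3$. Choose $i$ with $\rho_i$ odd. Then $(v,i)$ is odd on $c$ exactly when ${\rm val}_\rho(f_{v,i})$ is odd, and the same holds for $c'$. It follows that
\[
v(c')\in\sigma(c).
\]

For each chamber $c'$, choose an open neighbourhood of $c'\cap\Sp$ in $\Sp$ that meets only those chambers which meet $c'\cap\Sp$. Let $(\varphi_{c'})$ be a partition of unity subordinate to these neighbourhoods. The continuous map $g=\sum_{c'}\varphi_{c'}\,v(c')$ sends $c\cap\Sp$ into the simplex $\sigma(c)$. So it solves the diagram.

\medskip
\noindent\emph{From a map to functions.}
Let $g$ be a solution, with barycentric coordinates $g_v$, and let $n$ be the number of vertices. Consider the functions
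\[
T(\omega)=\max_{a\in I}\langle a,\omega\rangle-\max_{b\in J}\langle b,\omega\rangle,
\]
where $I,J\subset\Q^3$ are finite and nonempty. They are closed under sums, rational multiples, maxima and minima. They can approximate any two prescribed values at two distinct points of $\Sp$. By the lattice form of the Stone--Weierstrass theorem, they are dense in the continuous functions on $\Sp$.

Approximate $g_v-\frac1{2n}$ within $\frac1{4n}$ by such a function, and multiply by a suitable large integer. We obtain $T_v$, given by sets $I_v,J_v\subset2\Z^3$, such that for $\omega\neq0$
\[
T_v(\omega)\ge2|\omega|\ \text{ if }g_v(\omega/|\omega|)\ge\tfrac1n,\qquad
T_v(\omega)\le-2|\omega|\ \text{ if }g_v(\omega/|\omega|)=0 .
\]
Put
\[
G_v=\frac{\sum_{a\in I_v}x^{-a}}{\sum_{b\in J_v}x^{-b}},\qquad f_{v,i}=1-x_iG_v .
\]
The function $G_v$ is positive at all real points with nonzero coordinates. So $f_{v,i}>0$ wherever $x_i<0$.

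At the point with coordinates $x_i=e^{-\omega_i}$, the element $1-x_i$ has the sign of $\omega_i$, and
\[
\log(x_iG_v)=T_v(\omega)-\omega_i+O(1).
\]
Hence there is $r>0$ with the following property. For $|\omega|>r$ and all $i$, we have $f_{v,i}<0$ if $g_v(\omega/|\omega|)\ge1/n$, and $f_{v,i}>0$ if $g_v(\omega/|\omega|)=0$. Some barycentric coordinate is at least $1/n$, and the vertices with nonzero coordinate form a simplex of $\Delta_\tau$. So the conclusion of (S2) holds at these points.

The points with $|\omega|\le r$ form a compact subset of the open cube $(0,2N)^3$ for some integer $N$. For large $l$ the polynomial
\[
\varepsilon=N^{2l}-\sum_{i=1}^3(x_i-N)^{2l}
\]
is positive on this compact set. It is negative wherever some $x_i<0$.

Thus (S1) and (S2) hold at every real point where all the letters are defined and nonzero. By Tarski's transfer principle, the sign vector of the letters at any ordering of $K$ occurs at such a point. So (S1) and (S2) hold at all orderings.
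\end{proof}

Lemma \ref{word} and Theorem \ref{real} prove the first assertion of Theorem \ref{A}.

\chapter{Relation to the $H^2$ of a semisimple band}\label{c5}

Let $(c_{ij})$ be an $r\times s$ matrix of rank $r$ over $\F_2$. It defines a surjection $\mu_2^s\to\mu_2^r$. Let $H$ be the quotient of ${\rm SL}_2^s$ by the kernel of this surjection. Then $H$ is split semisimple, with centre $\mu_2^r$ and adjoint group ${\rm PGL}_2^s$.

The group $H^2(K,\mu_2^r)=\Br(K)[2]^r$ acts simply transitively on $H^2(K,{\rm lien}(H))$. The translate of the unit class by $\alpha=(\alpha_i)$ is neutral if and only if $\alpha$ is the coboundary of a ${\rm PGL}_2^s$-torsor; see \cite[IV.3]{Gi} and \cite[Prop.~2.3]{Bo}. In other words, it is neutral if and only if the linear system
\begin{equation}\label{lin}
\sum_{j=1}^sc_{ij}Q_j=\alpha_i\qquad(1\le i\le r)
\end{equation}
has a solution in classes $Q_j$ of quaternion algebras over $K$. Theorem \ref{C} is therefore contained in the following statement, which also specifies the form of the input.

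\begin{theorem}\label{ss}
Let $K$ be finitely generated of transcendence degree at least $3$ over an algebraically closed field $k$ of characteristic $0$. There are $x,y,z\in K$ such that no algorithm decides whether a system \eqref{lin} has a solution in quaternion classes, even when every $\alpha_i$ is given as a sum of some of the five classes
\[
(x,y),\quad(z,x),\quad(z,1-x),\quad(z,y),\quad(z,1-y).
\]
\end{theorem}

The index formula (Q3) will only tell us that a monomial is a slot \emph{or a square}. We first strengthen Proposition \ref{mono} so that this is enough.

\begin{lemma}\label{nosq}
From $\Sigma$ one can compute a list $\mathcal M'_\Sigma$ of monomials for which Proposition \ref{mono} remains true when $\Wb$ is replaced by $\Wb\cup\{1\}$ in part {\rm(ii)}.
\end{lemma}

\begin{proof}
For each $m\in\mathcal M_\Sigma$ take new unknowns $h,h'$, and add to $\mathcal M_\Sigma$ the monomials
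\[
h,\quad hf_{p_1}f_{p_2},\quad h',\quad h'f_{p_1}f_{p_4},\quad mf_{e_3}h,\quad mf_{e_3}h',\quad mhh'.
\]
Note that $e_3$ lies on neither of the lines $p_1p_2$ and $p_1p_4$, in either characteristic.

(i) Let $m=q(v)$. A line through $v$ and $e_3$ meets $p_1p_2$ in a point $u$ and $p_1p_4$ in a point $u'$. Put $h=q(u)$ and $h'=q(u')$, and apply Lemma \ref{key}(iii).

(ii) Suppose that $\lambda$ maps all the monomials into $\Wb\cup\{1\}$. It suffices to show that $\lambda(m)\ne1$. Since $p_1\ne p_2$ and $b(p_1,p_2)=xy\ne0$, Lemma \ref{key} shows that $\lambda(f_{p_1}f_{p_2})\notin\Wb\cup\{1\}$. So neither $\lambda(h)$ nor $\lambda(hf_{p_1}f_{p_2})$ equals $1$. Hence $\lambda(h)=\qb(u)$ for a point $u$ on $p_1p_2$. In the same way $\lambda(h')=\qb(u')$ for a point $u'$ on $p_1p_4$.

Assume $\lambda(m)=1$. As $u,u'\ne e_3$, the fifth and sixth monomials give $b(e_3,u)=b(e_3,u')=0$. So $u=(1:1:0)$ and $u'=(y:1:0)$. These points are distinct, and $b(u,u')=xy+y\ne0$. Hence $\lambda(mhh')\notin\Wb\cup\{1\}$, a contradiction.
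\end{proof}

\begin{proof}[Proof of Theorem \ref{ss}]
Choose a divisorial valuation of $K$ over $k$, with uniformizer $z$ and residue field $K_1$. By Lemma \ref{pair}, $K_1$ contains a dyadic pair. Lift it to $x,y\in K$; the lifts are algebraically independent over $\Qb$.

Write each $m\in\mathcal M'_\Sigma$ as $c_m\prod_ff^{e(m,f)}$, where $f$ runs through the unknowns and $c_m$ is a monomial in $x,1-x,y,1-y$. Consider the system
\[
Q'_m+\sum_fe(m,f)\,Q_f=(z,c_m),\qquad Q''_m+Q'_m=(x,y)\qquad(m\in\mathcal M'_\Sigma)
\]
in quaternion classes $Q_f,Q'_m,Q''_m$. The columns of the $Q'_m$ and $Q''_m$ show that its rows are independent. We claim that it is solvable if and only if $\Sigma$ has a solution in $\OO$.

\begin{itemize}
\item Suppose that $\Sigma$ has a solution. Choose the unknowns $f$ in $\Qb(x,y)^\times$ by part (i) of Lemma \ref{nosq}. By (Q2), $(x,y)=(g_m,m)$ for some $g_m$. Take $Q_f=(z,f)$, $Q'_m=(z,m)$ and $Q''_m=(zg_m,m)$.

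\item Suppose that the system is solvable. Over the completion of $K$, write $Q_f=\gamma_f+(z,f)$ as in (Q3). This assigns to each unknown $f$ a square class of $K_1$. For some $\gamma_m\in\Br(K_1)[2]$ we then have
\[
Q'_m=\gamma_m+(z,m),\qquad Q''_m=\gamma_m+(x,y)+(z,m).
\]
Both classes have index at most $2$. If $m$ is not a square in $K_1$, then by (Q3) the field $K_1(\sqrt m)$ splits both $\gamma_m$ and $\gamma_m+(x,y)$. So it splits $(x,y)$, and $m$ is a slot by (Q2). In all cases $\lambda(m)\in\Wb\cup\{1\}$. Part (ii) of Lemma \ref{nosq}, applied to $K_1$, gives a solution of $\Sigma$.\qedhere
\end{itemize}
\end{proof}

\subsubsection*{Some final considerations}

\begin{enumerate}
\item For the groups $B_\Sigma$, every failure of neutrality is explained by a valuation that is nontrivial on the constant field. The gerbe is defined in characteristic $0$, but what prevents it from having a section is the absence of a rational point on a projective scheme in characteristic $2$.

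\item The exact sequence of \cite{Deb} reduces the lifting of a torsor to the neutrality of a class. Theorems \ref{B} and \ref{C} show that, over these function fields, neutrality cannot be reduced further to any condition that can be checked by an algorithm. By Theorem \ref{A}, the finite criterion of \cite{MS} has no extension to kernels of nilpotency class two.

\item Our methods leave the following questions open.
\begin{enumerate}
\item[(i)] Do Theorems \ref{A} and \ref{B} have analogues for $p$-groups with $p$ odd?
\item[(ii)] Is the lifting problem decidable over $\overline\F_p(x,y)$? This field has neither orderings nor valuations of mixed characteristic.
\end{enumerate}
\end{enumerate}

\end{document}
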